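# Stability of the spectral gap and of the integer quantum Hall effect under unscreened Coulomb repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic, finite-range band insulator in dimension $d$ keeps a volume-independent spectral gap under a weak repulsion $|x|^{-\alpha}$, for all $\alpha>\max(0,d-2)$. Previous stability theorems require $\alpha>d$. Our result covers two-dimensional electrons with the physical $1/|x|$ interaction. For these we also prove that the Kubo Hall conductance is quantized and equals its non-interacting value.

## 1. Introduction

### The model

Let $\Gamma=\mathbb Z^d\times\{1,\dots,m\}$, with the site $(n,a)$ placed at $n+r_a\in\mathbb R^d$. Positions may coincide, which allows for spin. In expressions such as $x-y$, sites stand for their positions.

Let $h$ be a Hermitian kernel and $w$ a real symmetric kernel on $\Gamma$. Both are $\mathbb Z^d$-periodic and vanish for $|x-y|>R$, where $R\ge2$. Assume
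$$\operatorname{spec}h\cap(-\Delta,\Delta)=\emptyset,\qquad \Delta>0,$$
and let $m_0$ be the number of negative Bloch bands. Let $\nu$ be a real periodic background charge whose sum over a unit cell is $m_0$.

For integers $L\ge100R$, put $\Lambda=\Gamma/L\mathbb Z^d$ and $\mathbb T=\mathbb R^d/L\mathbb Z^d$. Distances and closed balls $B(z,r)$ are taken in $\mathbb T$. On the fermionic Fock space over $\Lambda$, let $n_x=c_x^*c_x$, $\rho_x=n_x-\nu_x$, and
$$H=H^0+\lambda\sum_{x,y}\big(v_L(x-y)+w_{xy}\big)\rho_x\rho_y,\qquad H^0=\sum_{x,y}h_{xy}c_x^*c_y. \tag{1}$$

Here $v_L(x)=|x|^{-\alpha}+O(L^{-\alpha})$ is the periodic (Ewald) version of $|x|^{-\alpha}$. Its additive constant is fixed by (2) below. We set $v_L(0)=0$, since $w$ supplies any on-site interaction.

### Previous results

*Gap stability.* Hastings [H] and De Roeck–Salmhofer [DS] proved that a free-fermion gap survives weak, sufficiently decaying interactions. The theorem of [DS] needs only absolute summability, which here means $\alpha>d$. For $\alpha<d$ it applies to (1) only when $\lambda\lesssim L^{\alpha-d}$. The power-law results of Lapa–Levin [LL], Wang–Hazzard [WH] and Teufel–Wessel [TW] also require at least summability.

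*Hall conductance.* Hastings–Michalakis [HM] and Bachmann–Bols–De Roeck–Fraas [BBDF] proved quantization for short-range interactions, assuming a gap. Giuliani–Mastropietro–Porta [GMP] proved it for weak short-range interactions without that assumption. Marcelli–Miyao–Monaco–Teufel–Wesle [MMMTW] recently treated arbitrary magnetic flux, again with short-range interactions.

All these works exclude the Coulomb interaction. To my knowledge, both gap stability and Hall quantization were open for it.

### New results

**Theorem 1.** Let $\alpha>\max(0,d-2)$. There are $\lambda_0,C>0$, independent of $L$, such that for $0\le\lambda\le\lambda_0$ the operator $H$ has a unique ground state in the full Fock space. This state has $m_0L^d$ particles, and the gap above it is at least $\Delta-C\lambda\ge\Delta/2$. The constants depend on $h$ only through $R$, $\Delta$ and $\max|h_{xy}|$.

For $d=2$, define $H(\theta)$ by replacing $h_{xy}$ on $\Gamma$ with $e^{i\theta\cdot(x-y)/L}h_{xy}$. This only shifts the Bloch momentum, so Theorem 1 holds uniformly in $\theta\in\mathbb R^2$. Let $\Pi(\theta)$ be the ground state projection. The Kubo Hall conductance, in units of $e^2/\hbar$, is
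$$\kappa(\theta)=i\operatorname{tr}\Pi[\partial_1\Pi,\partial_2\Pi].$$
Let $\mathrm{Ch}=\frac{i}{2\pi}\int\operatorname{tr}P(k)[\partial_1P(k),\partial_2P(k)]\,dk\in\mathbb Z$ be the Chern number of the Fermi projection $P=1_{h<0}$.

**Theorem 2.** Let $d=2$, $\alpha>0$ and $0\le\lambda\le\lambda_0$. For every $\theta$,
$$|2\pi\kappa(\theta)-\mathrm{Ch}|\le CL^{-\alpha/4}.$$

The Coulomb case is $\alpha=1$. No interacting gap is assumed, and there is no averaging over $\theta$.

### Method

Two of our estimates resemble those in the single-scale analysis of insulators by Feldman, Knörrer and Trubowitz [FKT]. After Wick ordering, they control a scale by two numbers. The *contraction bound* is an $L^1$–$L^\infty$ norm that controls propagation. The *integral bound* is a Hilbert space norm that controls the moments of the field.

Our two bounds concern the charge density smeared over a length $\ell$. By charge conservation, both bounds involve only gradients of the smearing function, and both are governed by $\ell^{d-2-\alpha}$. Inequality (5) is our contraction bound, and Lemma 4 is our integral bound.

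The power series of [FKT] is unavailable here, because Theorem 1 fails for $\lambda<0$ (Section 7). The main new step is Lemma 5. It splits the interaction at each scale into a large *positive* operator that annihilates the current ground state and a quasi-local operator of small norm.

We also use quasi-adiabatic continuation [HW, BMNS], a relative bound in the style of [BH, MZ], and the doubling trick of [H]. The versions we need are proved below.

Throughout, $\delta=\alpha+2-d>0$ and $0\le\lambda\le1$. Constants do not depend on $L$, $\lambda$, or the parameters $s,z$ introduced next.

## 2. Switching on one scale at a time

Fix a smooth radial $\varphi\ge0$ supported in the unit ball. By scaling, it can be normalized so that
$$\int_0^\infty\ell^{-\alpha}(\varphi*\varphi)(x/\ell)\,\frac{d\ell}{\ell}=|x|^{-\alpha}\qquad(x\ne0).$$
For $\ell\le dL$, let $g_\ell(x)=\ell^{-\alpha/2}\sum_{n\in\mathbb Z^d}\varphi((x+Ln)/\ell)$. For $\ell>dL$, let $g_\ell$ be the same function minus its mean over $\mathbb T$. For distinct positions, set
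$$v_L(x-y)=\int_0^\infty\frac{d\ell}{\ell}\int_{\mathbb T}g_\ell(x-z)g_\ell(y-z)\,\frac{dz}{\ell^d}. \tag{2}$$
This is the sum of the periodic images of $|x|^{-\alpha}$, with only the zero Fourier mode modified.

The function $g_\ell$ is supported in $B(0,\ell)$, and
$$|\partial^\beta g_\ell|\le C\ell^{-\alpha/2-|\beta|}\min(1,L/\ell),\qquad|\beta|\le d+1. \tag{3}$$
For $\ell\le dL$ this holds because boundedly many images overlap. For $\ell>dL$ it follows from Poisson summation and the rapid decay of $\hat\varphi$.

For a real parameter $s$, write
$$\ell=\ell(s)=\max(1,e^s),\qquad \sigma=\ell^{-\delta/2}.$$
For $s\ge0$, put
$$A_{s,z}=\sum_xg_\ell(x-z)\rho_x,\qquad V_{s,z}=A_{s,z}^2.$$

The interaction in (1) is $\lambda\int_0^\infty ds\int V_{s,z}\,dz/\ell^d$ plus $\lambda$ times a periodic quadratic form in $\rho$ with bounded coefficients and range $R$. Write this form as $\int W_z\,dz$, with $W_z$ self-adjoint, $\|W_z\|\le C$, and support in $B(z,R+1)$. Set $V_{s,z}=W_z$ for $-1\le s<0$.

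Define a path of translation-invariant Hamiltonians by
$$H_{-1}=H^0,\qquad \partial_sH_s=\lambda\int_{\mathbb T}V_{s,z}\,\frac{dz}{\ell^d}. \tag{4}$$
It is piecewise $C^1$. At fixed $L$, it converges in norm to $H$ as $s\to\infty$.

We have $H_s-H^0=\sum u(x,y)\rho_x\rho_y$, where $u$ is real, symmetric and zero for $|x-y|>C\ell$. Since $\alpha>0$, also $|u|\le C$. The contraction bound is
$$\sum_{x',y'}|h_{x'y'}|\,\big|u(x,x')-u(y,x')-u(x,y')+u(y,y')\big|\le C(1+|x-y|). \tag{5}$$
To prove it, use (3) at each scale $\ell'\le\ell$:
$$\sum_{x',y'}|h_{x'y'}|\,|g_{\ell'}(x'-z)-g_{\ell'}(y'-z)|\le C\ell'^{\,d-\alpha/2-1},$$
$$\int|g_{\ell'}(x-z)-g_{\ell'}(y-z)|\,\frac{dz}{\ell'^{\,d}}\le C|x-y|\,\ell'^{-\alpha/2-1}.$$
The product is $C|x-y|\ell'^{-\delta}$, which is integrable against $d\ell'/\ell'$ on $[1,\infty)$. The finite-range part contributes at most $C$.

## 3. Locality

### Quasi-local operators

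Add an auxiliary fermion $c'_x$ at every site. Operators of the original system act on the doubled Fock space in the natural way. The letter $\gamma$ denotes one of the Majorana generators of either copy, with $\gamma=\gamma^*$ and $\gamma^2=1$.

Fix $(s,z)$ and an integer $k\ge1$. On even operators, let $\mathbb E_k$ be the composition of the maps $O\mapsto\frac12(O+\gamma O\gamma)$ over all $\gamma$ outside $B(z,k\ell)$. It is a positive contractive projection onto the even operators supported in that ball. By telescoping,
$$\|O-\mathbb E_kO\|\le\sum_{\gamma\text{ outside }B(z,k\ell)}\|[O,\gamma]\|. \tag{6}$$

For a family of even operators $O=O_{s,z}$, write $O\in\mathcal C(a)$ if
$$\|O\|\le Ca,\qquad\|O-\mathbb E_kO\|\le C_p\,a\,k^{-p}\quad\text{for all }k,p\ge1.$$
Call $O$ *tame* if $O\in\mathcal C(\ell^n)$ for some fixed $n$. We use three facts.

**(a)** Sums and products of tame operators are tame.

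**(b)** If $M\ge0$ is tame and $\mu$ is a fixed negative power of $\ell$, then $(\mu+M)^{-1}$ is tame. Indeed, it differs from $(\mu+\mathbb E_kM)^{-1}$ by at most $\mu^{-2}\|M-\mathbb E_kM\|$.

**(c)** If $O$ is tame and $\|O\|\le C\sigma$, then $O\in\mathcal C(\sigma^{1/2})$. Indeed, $\min(\sigma,\ell^nk^{-p})\le\sigma^{1-\vartheta}\ell^{n\vartheta}k^{-p\vartheta}$. Fix $\vartheta>0$ small and recall that $p$ is arbitrary.

### The dynamics

Let $\tau_t(O)=e^{itH_s}Oe^{-itH_s}$.

**Lemma 1.** Let $O$ be an even operator of the original system, supported in a set of sites $Y$. For $\gamma$ located at $y$,
$$\|[\tau_tO,\gamma]\|\le C\ell^{2d}\|O\|\exp\Big(C|t|-\frac{\operatorname{dist}(y,Y)}{2\ell}\Big). \tag{7}$$
Consequently, if $f$ is a fixed bounded function that decays faster than any power, then $O\mapsto\int f(t)\tau_tO\,dt$ preserves tameness of operators of the original system.

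*Proof.* Assume $\|O\|=1$ and $t\ge0$; negative times are treated identically. Put $D_t(X)=\|[O,\tau_tX]\|$.

Suppose $[X,H_s]=X'+\Psi X$, with $\Psi$ self-adjoint and $\|X\|\le1$. Then $f_t=[O,\tau_tX]$ satisfies
$$i\partial_tf_t=\tau_t(\Psi)f_t+[O,\tau_tX']+[O,\tau_t\Psi]\,\tau_tX.$$
The first term generates left multiplication by a unitary. Hence, however large $\Psi$ is,
$$D_t(X)\le D_0(X)+\int_0^t\big(D_{t'}(X')+D_{t'}(\Psi)\big)\,dt'. \tag{8}$$

Let $b_{xy}=c_x^*c_y$ and $\Phi_x=2\sum_yu(x,y)\rho_y$. With real constants,
$$[c_x,H_s]=[c_x,H^0]+(\Phi_x+\mathrm{const})\,c_x,$$
$$[b_{xy},H_s]=[b_{xy},H^0]+(\Phi_y-\Phi_x+\mathrm{const})\,b_{xy}.$$
Moreover,
$$[\Phi_x,H_s]=2\sum_{x',y'}h_{x'y'}\big(u(x,x')-u(x,y')\big)\,b_{x'y'}. \tag{9}$$

Set $\omega(x)=\sum_{y\in Y}e^{-|x-y|/\ell}$, so that $\omega(x')\le e^{|x-x'|/\ell}\omega(x)$. Let $\xi(t)$ and $\zeta(t)$ be the smallest numbers such that, for all $x,y$,
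$$D_t(b_{xy})\le\xi(t)\,\omega(x)e^{2|x-y|},\qquad D_t(\Phi_y-\Phi_x)\le\zeta(t)\,\omega(x)e^{2|x-y|}.$$
Since $u$ is bounded and has range $C\ell$, we have $D_0(\Phi_x)\le C\omega(x)$. Also $D_0(b_{xy})=0$ unless $x$ or $y$ lies in $Y$. Thus $\xi(0),\zeta(0)\le C$.

Commutation with $H^0$ moves one index of $b_{xy}$ by at most $R$. So (8) gives
$$\xi(t)\le C+\int_0^t(C\xi+\zeta).$$
In $[\Phi_y-\Phi_x,H_s]$, only sites $x'$ within $C\ell$ of $x$ or $y$ occur. For these, $\omega(x')\le C\omega(x)e^{|x-y|}$. By (9), (5) and $1+|x-y|\le e^{|x-y|}$,
$$\zeta(t)\le C+C\int_0^t\xi.$$
Grönwall's inequality gives $\xi(t)\le Ce^{Ct}$.

Now (9) yields $D_t(\Phi_x)\le C\ell^de^{Ct}\omega(x)$. Applying (8) to $c_x$ and using Grönwall again gives $D_t(c_x)\le C\ell^de^{Ct}\omega(x)$. The same argument for $O^*$ handles $c_x^*$. Auxiliary generators commute with $\tau_tO$. Since $\omega(y)\le C\ell^de^{-\operatorname{dist}(y,Y)/(2\ell)}$, this proves (7).

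For tame $O$, apply (6) and (7) to $\mathbb E_kO$:
$$\|\tau_tO-\mathbb E_{2k}\tau_tO\|\le2\|O-\mathbb E_kO\|+C\ell^{3d}\|O\|e^{C|t|-k/4}.$$
Use this for $|t|\le ck$, with $c$ small, and use the decay of $f$ for $|t|>ck$. ∎

### Flows through increasing scales

**Lemma 2.** Let $K_{s,z}\in\mathcal C(\varepsilon_s)$ be self-adjoint, for $s$ in an interval starting at $-2$, with $\int\varepsilon_s\,ds\le C$. Define
$$K_s=\int K_{s,z}\frac{dz}{\ell^d},\qquad\partial_sU_s=iK_sU_s,\qquad U_{-2}=1.$$
If $O_{s,z}$ is tame, so is $U_s^*O_{s,z}U_s$.

*Proof.* By telescoping with the $\mathbb E_k$, write $K_{s,z}=\sum_{k\ge1}K^k_{s,z}$. Each piece is self-adjoint, is supported in $B(z,k\ell(s))$, and has norm at most $C_q\varepsilon_sk^{-q}$ for every $q$.

Fix the final parameter $s$, its length $\ell$, an exponent $p$, and a generator $\gamma$ at $y$. For $s_1\le s$, let $T(s_1)$ be the smallest constant such that
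$$\|[U_{s'}^*OU_{s'},\gamma]\|\le T(s_1)\,\|O\|\,r^d\big(1+\operatorname{dist}(y,B)/\ell\big)^{-p}$$
for all $s'\le s_1$, all balls $B$ of radius $r\ge\ell(s')$, and all even $O$ supported in $B$. It is finite because the system is finite.

Let $K^B$ be the part of $K$ made of pieces whose ball meets $B$. Then $\partial(U^*OU)=-i[U^*K^BU,U^*OU]$. Take the commutator with $\gamma$ and apply the Jacobi identity. One term generates a unitary conjugation, so
$$\|[U_{s'}^*OU_{s'},\gamma]\|\le\|[O,\gamma]\|+2\|O\|\int_{-2}^{s'}\|[U_{s''}^*K^B_{s''}U_{s''},\gamma]\|\,ds''.$$

Put $\ell''=\ell(s'')\le\min(r,\ell)$. The centres $z$ for which $B(z,k\ell'')$ meets $B$ fill a volume at most $C(kr)^d$. Each such ball is at distance at least $\operatorname{dist}(y,B)-2k\ell$ from $y$. The integrand is therefore at most
$$\sum_k\frac{C(kr)^d}{\ell''^{\,d}}\;C_q\varepsilon_{s''}k^{-q}\;T(s'')\,(k\ell'')^d\,(1+2k)^p\big(1+\operatorname{dist}(y,B)/\ell\big)^{-p}.$$
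Taking $q$ large gives $T(s_1)\le2+C_p\int_{-2}^{s_1}\varepsilon_{s''}T(s'')\,ds''$. Hence $T(s)\le C_p$.

Apply this bound to $\mathbb E_kO$ and use (6). For $p>d$,
$$\|U_s^*OU_s-\mathbb E_{2k}(U_s^*OU_s)\|\le2\|O-\mathbb E_kO\|+C_p\|O\|\ell^{2d}k^{2d-p}.\qquad∎$$

### A relative bound

Let $\Xi$ be the state in which the original copy is empty and the auxiliary copy is full. Put
$$\mathcal N_B=\sum_{x\in B}(n_x+1-n'_x),\qquad\mathcal N=\mathcal N_{\mathbb T}.$$

**Lemma 3.** If $X_z\in\mathcal C(\varepsilon)$ are self-adjoint and $X_z\Xi=0$, then $\int X_z\,dz/\ell^d\ge-C\varepsilon\,\mathcal N$.

*Proof.* Fix $z$ and write $X=X_z$. Let $\pi_k$ project onto the kernel of $\mathcal N_{B(z,k\ell)}$. Put $\pi_0=1$ and $q_k=\pi_{k-1}-\pi_k$. Then
$$\sum_{k\ge1}q_k=1-|\Xi\rangle\langle\Xi|,\qquad q_k\le\mathcal N_{B(z,k\ell)}.$$

The projection $\pi_k$ is minimal in the algebra of the ball, so $\|(\mathbb E_kX)\pi_k\|=\|(\mathbb E_kX)\Xi\|$. Since $X\Xi=0$, it follows that $\|X\pi_k\|\le2\|X-\mathbb E_kX\|$. By self-adjointness, $\|q_jXq_k\|\le C_p\varepsilon\max(j,k)^{-p}$. Therefore
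$$|\langle\psi,X\psi\rangle|\le C_p\varepsilon\sum_{j,k}\frac{\|q_j\psi\|\,\|q_k\psi\|}{\max(j,k)^p}\le C_p\varepsilon\sum_kk^{1-p}\langle\psi,\mathcal N_{B(z,k\ell)}\psi\rangle.$$
Finally, $\int\mathcal N_{B(z,k\ell)}\,dz/\ell^d\le Ck^d\mathcal N$. Take $p=d+3$. ∎

## 4. Analysis of a single scale

In this section we assume:

**(G)** For every $s'\in[-1,s]$, the operator $H_{s'}$ has a unique ground state and a gap of at least $\Delta/2$.

Write $\Omega=\Omega_s$ and $E=E_s$ for the ground state and its energy, and $\langle\cdot\rangle$ for the expectation in $\Omega$. By uniqueness, this expectation is translation invariant. By continuity in $s$, the particle number is $m_0L^d$.

**Lemma 4 (integral bound).** For $s\ge0$ and $A=A_{s,z}$, we have $\langle e^{c|A|/\sigma}\rangle\le C$.

*Proof.* First we bound the mean. The function $\langle\rho_x\rangle$ is bounded and periodic, and sums to zero over a cell. With $\hat g_\ell(k)=\int_{\mathbb T}g_\ell(x)e^{-ik\cdot x}dx$,
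$$\sum_{n\in\mathbb Z^d/L\mathbb Z^d}g_\ell(n+r_a-z)=\sum_{k\in2\pi\mathbb Z^d}\hat g_\ell(k)e^{ik\cdot(r_a-z)}.$$
The term $k=0$ does not depend on $a$, so it cancels in $\langle A\rangle$. For $k\neq0$, (3) gives $|\hat g_\ell(k)|\le C|k|^{-d-1}\ell^{-\alpha/2-1}$. Hence $|\langle A\rangle|\le C\sigma$.

For the fluctuations we use the Gromov–Milman argument that a gap implies concentration [GM]. Write $g_x=g_\ell(x-z)$, and let $\psi=e^{tA}\Omega$ with $t$ real and $|t|\le c/\sigma$. Then $e^{tA}H_se^{-tA}\psi=E\psi$. The interaction commutes with $A$, so taking real parts gives
$$\langle\psi,(H_s-E)\psi\rangle=\sum_{x,y}h_{xy}\big(1-\cosh(t(g_x-g_y))\big)\langle\psi,c_x^*c_y\psi\rangle.$$
There are at most $C\ell^d$ nonzero terms, and in each $|g_x-g_y|\le C\ell^{-\alpha/2-1}\le C\sigma$. The right side is thus at most $Ct^2\sigma^2\|\psi\|^2$. By the gap,
$$\langle e^{2tA}\rangle-\langle e^{tA}\rangle^2\le Ct^2\sigma^2\langle e^{2tA}\rangle. \tag{10}$$

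Letting $t\to0$ shows that $A$ has variance at most $C\sigma^2$. So, for some $C_1$, the event $|A|>C_1\sigma$ has probability at most $1/16$. Take $t=\pm c/\sigma$ with $c$ small. By (10) and Cauchy–Schwarz,
$$\|\psi\|\le2\langle e^{tA}\rangle\le2e^{cC_1}+\tfrac12\|\psi\|.$$
Hence $\langle e^{\pm2cA/\sigma}\rangle\le C$. ∎

Fix a Schwartz function $f_0\ge0$ with $\int f_0=1$, $f_0(0)>0$, and Fourier transform supported in $(-\Delta/2,\Delta/2)$. The square of a suitable real band-limited function will do. The function $f_1(t)=1_{t\ge0}-\int_{-\infty}^tf_0$ decays faster than any power. Define
$$\overline X=\int f_0(t)\,\tau_tX\,dt,\qquad\mathcal IX=\int f_1(t)\,\tau_tX\,dt.$$
Both maps preserve tameness, by Lemma 1. The gap and an integration by parts give, respectively,
$$\overline X\,\Omega=\langle X\rangle\Omega,\qquad i[H_s,\mathcal IX]=\overline X-X. \tag{11}$$

The norm of $V_{s,z}$ can be of order $\ell^{2d-\alpha}$. The next lemma moves all of this large norm into a harmless term.

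**Lemma 5 (positive splitting).** There is a decomposition $V_{s,z}=V^+_{s,z}+Z_{s,z}$ in which $Z$ is self-adjoint and tame, and
$$V^+\ge0,\qquad V^+\Omega=0,\qquad\|Z\|\le C\sigma.$$

*Proof.* For $s<0$, take $V^+=0$. For $s\ge0$, write $A=A_{s,z}$ and define
$$\Theta=\min\big(1,(A^2/\sigma-1)_+\big),\qquad M=\overline\Theta\ge0,\qquad\mu=\sigma^4\ell^{-10d}.$$
The operator $\Theta$ is a function of the densities in $B(z,\ell)$. By Lemma 4,
$$\langle\Theta\rangle\le Ce^{-c/\sqrt\sigma}\le C\mu.$$

Put
$$F=\frac{\mu+\langle\Theta\rangle}{\mu+M}.$$
By (b), $F$ is tame. By (11), $M\Omega=\langle\Theta\rangle\Omega$, so $F\Omega=\Omega$ exactly. Functional calculus gives $\|F\|\le C$ and $FMF\le C\mu$.

Next we show that $F$ suppresses large values of $A$. Since $\Theta$ commutes with the interaction, $\|[H_s,\Theta]\|\le C\ell^d$. Since $f_0$ is bounded below near $0$, for $0<t_0\le c$ we have the operator inequalities
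$$\Theta\le\frac1{t_0}\int_0^{t_0}\tau_t\Theta\,dt+C\ell^dt_0\le\frac{CM}{t_0}+C\ell^dt_0.$$
Taking $t_0=c\sqrt\mu$ gives $F\Theta F\le C\ell^d\sqrt\mu$. Also $\|A\|\le C\ell^d$, so $A^4\le4\sigma^2+C\ell^{4d}\Theta$. Thus
$$\|A^2F\|^2=\|FA^4F\|\le C\sigma^2+C\ell^{5d}\sqrt\mu\le C\sigma^2.$$

The required operators are
$$V^+=(1-F)A^2(1-F),\qquad Z=A^2F+FA^2-FA^2F.\qquad∎$$

## 5. Proof of Theorem 1

**The free system.** Give the auxiliary fermions the Hamiltonian $H^{\rm aux}$ with one-particle operator $-h$, shifted to have ground state energy zero. Call its ground state $\Omega^{\rm aux}$. For $-2\le s<-1$, let
$$K_s=\frac\pi2\sum_{x,y}P_{xy}\,(c_x-c'_x)^*(c_y-c'_y),$$
where $P$ is the Fermi projection on $\ell^2(\Lambda)$. The standard Combes–Thomas estimate gives $|P_{xy}|\le Ce^{-c|x-y|}$, uniformly in $L$. So $K_s=\int K_{s,z}\,dz$ with self-adjoint $K_{s,z}\in\mathcal C(1)$.

The resulting unitary $U_{-1}$ is the second quantization of
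$$\begin{pmatrix}1-P&P\\P&1-P\end{pmatrix}.$$
It maps $\Xi$ to the Slater determinant of $\operatorname{ran}P\oplus\operatorname{ran}(1-P)$, which is the ground state of $H^0+H^{\rm aux}$. The operator $U_{-1}\mathcal NU_{-1}^*$ counts particles and holes relative to that state. Each costs at least $\Delta$, so
$$U_{-1}^*(H^0-E_{-1}+H^{\rm aux})U_{-1}\ge\Delta\,\mathcal N. \tag{12}$$

**The flow.** As long as (G) holds, continue the flow of Lemma 2 with
$$K_{s,z}=\lambda\,\mathcal IZ_{s,z}.$$
This generator is piecewise continuous in $s$ and commutes with $H^{\rm aux}$. By Lemmas 1 and 5 and fact (c), it belongs to $\mathcal C(\lambda\ell^{-\delta/4})$. Since $\int_{-1}^\infty\ell^{-\delta/4}ds<\infty$, Lemma 2 applies with uniform constants.

Set
$$G_s=U_s^*(H_s-E_s+H^{\rm aux})U_s.$$
By the Hellmann–Feynman formula, $\partial_sE_s=\lambda\int\langle Z_{s,z}\rangle\,dz/\ell^d$. With (4) and (11), this gives
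$$\begin{aligned}\partial_sG_s&=U_s^*\big(\partial_sH_s+i[H_s,K_s]-\partial_sE_s\big)U_s\\&=\lambda\int\big(U_s^*V^+_{s,z}U_s+X_{s,z}\big)\frac{dz}{\ell^d},\end{aligned} \tag{13}$$
where
$$X_{s,z}=U_s^*\big(\overline{Z_{s,z}}-\langle Z_{s,z}\rangle\big)U_s.$$

The vector $\chi_s=U_s^*(\Omega_s\otimes\Omega^{\rm aux})$ spans $\ker G_s$. Both terms in the integrand of (13) annihilate it. Differentiating $G_s\chi_s=0$ therefore gives $G_s\partial_s\chi_s=0$. So the kernel is constant and equals $\mathbb C\Xi$. In particular, $X_{s,z}\Xi=0$.

By Lemmas 1, 2 and 5, $X_{s,z}$ is tame and has norm at most $C\sigma$. By (c), it belongs to $\mathcal C(\ell^{-\delta/4})$. Drop the positive term in (13) and apply Lemma 3:
$$\partial_sG_s\ge-C\lambda\,\ell^{-\delta/4}\,\mathcal N.$$
Integrating from (12),
$$G_s\ge(\Delta-C_*\lambda)\,\mathcal N,\qquad G_s\Xi=0, \tag{14}$$
with $C_*$ independent of $s$ and $L$.

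**Closing the argument.** Let $\lambda\le\lambda_0=\min(1,\Delta/(4C_*))$. Since $\mathcal N\ge1$ on $\Xi^\perp$, (14) shows that the doubled system has gap at least $\Delta-C_*\lambda\ge3\Delta/4$. The same is then true of $H_s$.

Thus (G) implies a strictly better gap than it assumes. It holds at $s=-1$, and at fixed $L$ the eigenvalues are continuous in $s$. So (G) holds for all $s$. Letting $s\to\infty$ proves Theorem 1. ∎

## 6. Proof of Theorem 2

Now $d=2$, so $\delta=\alpha$. Every $H_s(\theta)$ with $s\in[-1,\infty]$ has gap at least $\Delta/2$. Define $\Pi_s$ and $\kappa_s$ from $H_s(\theta)$. Choose $s_1$ by
$$\ell(s_1)=L^{1-\eta},\qquad\eta=\frac{\alpha}{4+2\alpha}.$$
We show that $2\pi\kappa_{s_1}$ is quantized up to a negligible error, and that the remaining scales change it little.

**Step 1: the average** (as in [NTW]). The Hamiltonian $H_s(\theta+2\pi e_j)$ is the conjugate of $H_s(\theta)$ by $\exp(2\pi i\sum_xx_jn_x/L)$. These two unitaries commute and do not depend on $\theta$. The ground states therefore form a line bundle over $\mathbb R^2/2\pi\mathbb Z^2$.

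Its Chern number $\frac1{2\pi}\int\kappa_s\,d\theta$ is an integer and is continuous in $s$, hence constant. At $s=-1$, $\kappa_s(\theta)$ is $L^{-2}$ times the sum of the Bloch curvature $i\operatorname{tr}P[\partial_1P,\partial_2P]$ over the shifted momenta $k-\theta/L$. Consequently,
$$\frac1{2\pi}\int_{[0,2\pi]^2}\kappa_s(\theta)\,d\theta=\mathrm{Ch}. \tag{15}$$

**Step 2: $\kappa_{s_1}$ is almost constant** (adapting [BBDF]). Work at $s=s_1$. Call a quantity *negligible* if it is $O(L^{-p})$ for every $p$. An operator that is tame at $z$ is supported in $B(z,L/100)$ up to a negligible error.

By (11), $\partial_jH_s+i[H_s,\mathcal I\partial_jH_s]$ commutes with $\Pi_s$. It follows that $\partial_j\Pi_s=i[\mathcal I\partial_jH_s,\Pi_s]$. Write $\partial_jH_s=L^{-1}\sum_xJ_{j,x}$, where $J_{j,x}$ collects the terms $c_x^*c_y$ with first index $x$. It has norm at most $C$ and support in $B(x,R)$. Then
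$$\kappa_s=\frac i{L^2}\sum_{x,y}\langle O_{xy}\rangle,\qquad O_{xy}=[\mathcal IJ_{1,x},\mathcal IJ_{2,y}].$$
By Lemma 1, the terms with $|x-y|>L/10$ are negligible.

For any other term, choose coordinates $X(\cdot)$ on $\mathbb T$ in the square of side $L$ centred at $x$. Conjugate everything by $\exp(-i\theta\cdot\sum_{x'}X(x')n_{x'}/L)$. This leaves $\langle O_{xy}\rangle$, all norms and all supports unchanged.

In this gauge, $J_{1,x}$ and $J_{2,y}$ do not depend on $\theta$. The Hamiltonian $H^\sharp$ depends on $\theta$ only through bonds crossing the boundary of the square. Thus $\partial_jH^\sharp$ is a sum of $O(L)$ bounded hopping terms at distance at least $L/3$ from $x$ and $y$. Now
$$\partial_j\langle O_{xy}\rangle=i\big\langle[O_{xy},\mathcal I\partial_jH^\sharp]\big\rangle+\langle\partial_jO_{xy}\rangle.$$

The first term is negligible by tameness. For the second, Duhamel's formula gives, for either current $J$,
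$$\|\partial_j\tau_tJ\|\le\int_{|t'|\le|t|}\|[\partial_jH^\sharp,\tau_{t'}J]\|\,dt'.$$
By (7) this is negligible for $|t|\le cL^\eta$, and it is always at most $CL|t|$. The decay of $f_1$ then makes $\partial_jO_{xy}$ negligible.

So the oscillation of $\kappa_{s_1}$ is negligible. By (15), $2\pi\kappa_{s_1}(\theta)-\mathrm{Ch}$ is negligible.

**Step 3: the remaining scales.** Lemma 4 gives $\|A_{s,z}^2\Omega_s\|\le C\ell^{-\alpha}$. By the gap,
$$\|\partial_s\Pi_s\|\le C\|(\partial_sH_s)\Omega_s\|\le C(L/\ell)^2\ell^{-\alpha}.$$
Integrating, uniformly in $\theta$,
$$\|\Pi_\infty-\Pi_{s_1}\|\le CL^{2\eta-\alpha(1-\eta)}=CL^{-\alpha/2}. \tag{16}$$

To pass to derivatives, we claim that for all $s\in[-1,\infty]$,
$$\|\partial_j\Pi_s\|+\|\partial_j^2\Pi_s\|\le C. \tag{17}$$

In two dimensions, $\|\partial_j^2H_s\|\le C$. Second-order perturbation theory gives $\partial_j^2E_s\le C$. Since $E_s$ is $2\pi$-periodic, Taylor expansion from a minimum shows that its oscillation on each coordinate line is at most $C$. Hence
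$$H_s(\theta)\mp\partial_jH_s(\theta)+C\ \ge\ H_s(\theta\mp e_j)\ \ge\ E_s(\theta)-C.$$
With $S=H_s-E_s+1$, this says $\|S^{-1/2}(\partial_jH_s)S^{-1/2}\|\le C$.

On the circle $|\zeta-E_s|=\Delta/4$, the gap gives $\|S^{1/2}(H_s-\zeta)^{-1}S^{1/2}\|\le C$. Differentiating the Riesz formula for $\Pi_s$ once and twice now proves (17).

Finally, apply Landau's inequality $\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$ to $f=\Pi_\infty-\Pi_{s_1}$ on coordinate lines. By (16) and (17), $\|\partial_jf\|\le CL^{-\alpha/4}$. The projections have rank one, so $|\kappa_\infty-\kappa_{s_1}|\le CL^{-\alpha/4}$. Together with Step 2, this proves Theorem 2. ∎

## 7. Scope

**Repulsion is necessary.** Let $\max(0,d-2)<\alpha<d$, $0<m_0<m$ and $\lambda<0$. Suppose the ground state were unique, with an $L$-independent gap, for all couplings in $[\lambda,0]$. The proof of Lemma 4 would apply to $H$ and every $A_{s,z}$. It would give $|dE/d\lambda|\le CL^d$, and so $E\ge-CL^d$.

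But fill a macroscopic part of the torus completely and leave the rest empty. This state has energy at most $CL^d-c|\lambda|L^{2d-\alpha}$, a contradiction for large $L$. So no method that treats both signs of $\lambda$ alike can prove Theorem 1.

**Other lattices.** The proofs use only the support and the bounds (3) of $g_\ell$. By a linear change of coordinates they apply to any Bravais lattice. In particular, they cover the gapped Haldane model and the Hofstadter model at rational flux, with the Fermi level in a gap.

**What is not proved.** Periodicity is used to bound $\langle A\rangle$, so disorder is not covered. The three-dimensional Coulomb potential is the excluded endpoint $\alpha=d-2$. There, (3) implies the derivative bounds for the exponent $1+\epsilon$ with a prefactor $L^{\epsilon/2}$, for any $0<\epsilon\le1$. The proof then gives a gap for $\lambda\le c_\epsilon L^{-\epsilon}$. This improves on the range $\lambda\lesssim L^{-2}$ given by [DS], but it is not uniform in $L$.
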